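\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\def\E{\mathbb{E}}
\def\eps{\epsilon}
\def\1{\mathbf{1}}
\def\F{\mathcal{F}}
\def\C{\mathcal{C}}
\def\Po{\mathrm{Po}}
\def\rsp{r_k^{\mathrm{SP}}}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{question}{Question}

\begin{document}

\title{The Random $k$-SAT Threshold for Every $k\ge 20$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that for every $k\ge 20$ the satisfiability threshold of random $k$-SAT equals the value predicted by survey propagation. Ding, Sly and Sun proved this for $k$ above an unspecified constant, so it was not known for any particular $k\ge3$. Our proof starts from the M\'ezard--Parisi formula and shows that no hierarchical trial improves on the one-step solution. The main tool is a spectral representation for the cost of adding a variable.

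We also prove that the $k$-SAT threshold is at least twice the NAE-$k$-SAT threshold. This inequality is an ingredient of the main proof, and it locates the threshold to within an additive $1.16$ for $6\le k\le 19$.
\end{abstract}

\section{Introduction}

A random $k$-SAT formula with $n$ variables and $\alpha n$ clauses passes abruptly from satisfiable to unsatisfiable as $\alpha$ grows. Friedgut \cite{Fri} proved that the transition is sharp. Carenini \cite{Car} recently proved that its location converges to a constant $r_k$. The remaining problem is to find $r_k$.

The problem matters also for variants of the model. Perkins \cite{Per} asked how far a limited choice among random clauses can move the threshold. As he pointed out, proving that it has moved requires crossing the whole gap between the known bounds on $r_k$. Here we close that gap for all $k\ge20$.

Statistical physics gives a precise prediction $\rsp$, computed from the survey propagation (SP) equations \cite{MPZ,MMZ}. Coja-Oghlan and Panagiotou \cite{COP} confirmed it up to an error that vanishes as $k\to\infty$. Ding, Sly and Sun \cite{DSS} then proved $r_k=\rsp$ for all $k\ge k_0$, by a very long second moment argument that leaves $k_0$ unspecified. Building on the interpolation method \cite{FL,PT}, Achlioptas and Vorobyev \cite{AV} have now proved $r_k\le\rsp$ for every $k\ge3$.

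Lower bounds for specific $k$ are much older. For $k=3$, algorithms give $3.52$ \cite{KKL,HS}, and spatial coupling gives $3.67$ for satisfying all but $o(n)$ clauses \cite{AHMU}. For $k\ge4$ the explicit bounds are those of Achlioptas and Peres \cite{AP}, which fall short of $\rsp$ by about $(k\ln2)/2$.

The M\'ezard--Parisi formula, proved in \cite{Pan1,OAI}, opens another route. Panchenko \cite{Pan2} used it to express $r_k$ through an optimization over hierarchies of arbitrary depth. He asked whether one can show directly from this formula that one step suffices, and whether this holds for every $k\ge 3$. Our contributions are the following.
\begin{enumerate}
\item We give such a direct proof, valid for all $k\ge20$. It does not use the lower bound of \cite{DSS}.
\item We show that the site term of the M\'ezard--Parisi functional is, after a linear isometry, the integral of one explicit function.
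\item We prove a replacement inequality that compares $k$-SAT with other constraint problems on any hypergraph. It improves the bounds of \cite{AP} for $4\le k\le 19$.
\end{enumerate}

Several ideas come from earlier work. Splitting a variable into two halves to prove convexity, and the resulting ascent property, appear for one-step trials in \cite{AV}. Exchanging constraints one at a time and tracking frozen variables is the combinatorial interpolation of \cite{BGT}, and is related to the comparison of clauses of different lengths in \cite{Fri,Car}. Our use of Hellinger distance is modeled on the Bhattacharyya parameter in coding theory \cite{RU}.

\section*{Notation}

We write $\Po(\lambda)$ for a Poisson variable of mean $\lambda$, and $h^\pm=\max(\pm h,0)$. For clause length $k$ and density $\alpha$ we set
\[
\lambda=k\alpha/2,\qquad \kappa=2^{-k}\alpha,\qquad \Lambda=2^{1-k}\lambda=k\kappa .
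\]
We use the Poincar\'e inequality for Poisson processes \cite{LP}: the variance of a function is at most the expected squared effect of adding one point, integrated against the intensity.

\section{Random $k$-SAT: The Model and Two Formulas}

Each clause consists of $k$ independent uniform literals. Requiring distinct variables, or taking a Poisson number of clauses, does not change $r_k$.

\paragraph{Survey propagation.} Start with a law on $[0,1)$, and let $\zeta$ be a product of $k-1$ independent samples from it. Let $\Pi,\Pi'$ be independent products of $\Po(\lambda)$ independent copies of $1-\zeta$. The SP map returns the law of
\begin{equation}\label{SP}
\eta=\frac{\Pi(1-\Pi')}{\Pi+\Pi'-\Pi\Pi'} .
\end{equation}
The \emph{score} of a fixed point, with independent samples $\eta_1,\dots,\eta_k$, is
\[
-\E\ln(\Pi+\Pi'-\Pi\Pi')+(k-1)\alpha\,\E\ln(1-\eta_1\cdots\eta_k).
\]

\begin{prop}[\cite{AV}]\label{AVprop}
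Let $k\ge4$ and $\alpha\in[2^k\ln2-2,\,2^k\ln2]$. The SP iteration started from the point mass at $1/2$ converges weakly to a fixed point with $\E[-\ln(1-\eta)]<\infty$. Its score is strictly increasing in $\alpha$ and has a unique zero $\rsp$ in the interior of this interval. Moreover $r_k\le\rsp$, and for $k\ge10$,
\[
\tfrac1{10}k^22^{-k}<2^k\ln2-\tfrac12(1+\ln2)-\rsp<\tfrac23k^22^{-k}.
\]
\end{prop}

\paragraph{The M\'ezard--Parisi formula.} Fix $D\ge 1$ and $0=y_0<y_1<\dots<y_D$, and put $t_i=1/y_i$. Random variables are revealed in \emph{levels} $0,\dots,D$, along a filtration $\F_0\subset\dots\subset\F_D$. Concretely, each is a function of $D+1$ independent uniform coordinates, one for each level, and independent variables use separate coordinates. For $J\in[0,\infty]$ define
\[
V_D(J)=J,\qquad V_{i-1}(J)=-t_i\ln\E\big[e^{-y_iV_i(J)}\mid\F_{i-1}\big],\qquad c(J)=\E V_0(J).
\]
We call $c(J)$ the \emph{cost} of $J$. Each $V_i$ is monotone, and is additive over independent variables.

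A \emph{trial} consists of the $y_i$ and a variable $h\in[-1,1]$ that is multiplied by an independent uniform sign at level $0$. Let $J_j$ be the minimum of $j$ independent copies of $h^+$. Let $X,X'$ be independent sums of $\Po(\lambda)$ independent copies of $J_{k-1}$, with the Poisson counts revealed at level $0$. Put
\[
\Gamma_{k,\alpha}(h)=c\big(\min(X,X')\big)-(k-1)\alpha\,c(J_k).
\]

\begin{prop}[{\cite[Theorem 1.1]{Pan2}}]\label{MPprop}
For $k\ge3$, $\ r_k=\inf\{\alpha:\Gamma_{k,\alpha}(h)>0\text{ for some trial}\}$.
\end{prop}

The functional in \cite{Pan2} is $-\Gamma$, and there only counts and signs are revealed at level $0$. Our trials are limits of those, obtained by letting the first positive parameter tend to $0$, so the infimum is the same.

\section{Results}

\begin{thm}\label{main}
For every $k\ge20$, $\ r_k=\rsp$.
\end{thm}

For example, $r_{20}=726816.651\ldots$ by Proposition \ref{AVprop}.

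For the second result, fix any $k$-tuples of variables $e_1,\dots,e_m$ and a nonempty set $R\subseteq\{0,1\}^k$. Let $\Phi$ place a clause with independent uniform signs on each tuple. Let $\Phi^R$ keep each tuple independently with probability $1/|R|$, and forbid each kept tuple from taking a value in an independent uniform translate of $R$ modulo $2$.

\begin{thm}\label{replace}
$\Pr[\Phi\text{ is satisfiable}]\ge\Pr[\Phi^R\text{ is satisfiable}]$. In particular,
\[
r_k\ge 2\,r_k^{\mathrm{NAE}}\qquad\text{and}\qquad r_k\ge2^{k-1}r_k^{\mathrm{XOR}},
\]
where $r_k^{\mathrm{NAE}}$ and $r_k^{\mathrm{XOR}}$ are the thresholds of random NAE-$k$-SAT and $k$-XORSAT.
\end{thm}

For the existence of $r_k^{\mathrm{NAE}}$ see \cite{Zak}. Since $r_3^{\mathrm{XOR}}=0.9179\ldots$ \cite{DM}, we recover the number $3.67$ of \cite{AHMU}. Doubling the NAE bounds of Achlioptas and Moore \cite[Table 1]{AM} gives the lower bounds below. The upper bounds are from \cite{AV}. For comparison, \cite{AP} gives $18.79$, $84.82$ and $704.94$ for $k=5,7,10$.
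\[
\begin{array}{c|ccccccc}
k&4&5&6&7&8&9&10\\\hline
r_k\ge&8.166&19.946&42.380&86.864&175.654&353.140&708.054\\
r_k\le&9.933&21.118&43.373&87.786&176.543&354.011&708.916
\end{array}
\]

\begin{thm}\label{two}
For every $k\ge6$, $\ r_k\ge2^k\ln2-2$.
\end{thm}

\section{Replacing Clauses}

\begin{proof}[Proof of Theorem \ref{replace}]
Pass from $\Phi$ to $\Phi^R$ one tuple at a time. Condition on the constraints on all other tuples, and suppose that their solution set $S$ is nonempty. If the current tuple takes two different values on $S$, no clause on it can eliminate all of $S$. If it takes one value, the clause eliminates $S$ with probability $2^{-k}$, and so does its replacement. Hence no step increases the probability of satisfiability. For the two consequences, take $R$ to be an antipodal pair, or the set of vectors of even weight.
\end{proof}

\begin{proof}[Proof of Theorem \ref{two}]
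The table covers $k\le9$. For $k\ge10$ we make the second moment bound of \cite{AM} explicit. Put $K=2^{k-1}$, $r=K\ln2-1$ and $\beta=r/(K-1)\in[0.6925,\ln 2)$. Two assignments at distance $xn$ both satisfy a random NAE constraint with probability $(1-1/K)^2f(x)$, where
\[
f=1+\frac g{K-1},\qquad g(x)=\frac{K(x^k+(1-x)^k)-1}{K-1}\in[0,1].
\]
Let $H$ be the binary entropy in nats and $I=\ln2-H$. We claim that $r\ln f\le I$. Given this, take $\theta<1$ and at most $\theta rn$ constraints. The second moment of the number of solutions, divided by its squared mean, is at most $\E e^{\theta nI(x)}$ with $xn\sim\mathrm{Bin}(n,1/2)$. This is bounded, because $\Pr[nI(x)\ge t]\le2e^{-t}$. So solutions exist with probability bounded away from $0$, and Theorem \ref{replace} gives $r_k\ge2r$.

To prove the claim, assume $x\le1/2$ and put $\rho=1-2x$. The ratio $g/\rho^2$ is a polynomial in $\rho^2$ with nonnegative coefficients, and is at most $0.37/0.64$ at $x=1/k$. For $x\ge1/k$ we therefore have $r\ln f\le\beta g\le\rho^2/2\le I$. For $x\le1/k$,
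\[
r\ln f\le\beta\Big(g-\frac{g^2}{2K}\Big)\le\beta\Big(1-\frac1{2K}\Big)-\beta\big(1-x^k-(1-x)^k\big)
\le\ln2-1.3\cdot2^{-k}-\beta kx\Big(1-\frac{kx}2\Big).
\]
As $H(x)\le x\ln(e/x)$, it suffices to show $x\phi(x)\le1.3\cdot2^{-k}$ for $\phi(x)=\ln(e/x)-\beta k(1-kx/2)$. For $x\le2^{2-k}$ we have $\phi(x)\le\ln(e/x)-k\ln2+0.15$, so $x\phi(x)\le e^{0.15}2^{-k}$. On $[2^{2-k},1/k]$ the function $\phi$ is convex and negative at both ends.
\end{proof}

\section{Proof of the Main Theorem}

Theorem \ref{main} follows from Propositions \ref{AVprop} and \ref{MPprop}, Theorem \ref{two}, and the following lemma.

\begin{lem}\label{MainLem}
If $k\ge20$ and $2^k\ln2-2\le\alpha<\rsp$, then $\Gamma_{k,\alpha}\le0$ for every trial.
\end{lem}

We first write $\Gamma$ as a difference of two convex functionals of a function $u$. The clause term is an integral of a function of $u$. The site term is an integral of a function of $\hat u$, where $u\mapsto\hat u$ is an isometry.

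Next we take an optimal trial with $\Gamma>0$ and test it in random $(k-1)$-SAT. By Theorem \ref{two} it cannot succeed there, and this forces it to reveal nearly all its information within a thin band of levels. Finally we place the SP solution at a level in this band. Both terms of $\Gamma$ have the same gradient there, and we show that the site term has the smaller Taylor remainder.

\subsection{Costs as integrals}

We use Ruelle's cascade; see \cite[Chapter 2]{PanBook}. Take a rooted tree of depth $D$ in which the edges below each vertex of depth $i-1$ carry the points of an independent Poisson process of intensity $y_ie^{y_ix}dx$ on $\mathbb R$. For a leaf $\gamma$ let $E_\gamma$ be the sum along its path. Only finitely many $E_\gamma$ lie below any given bound. Put independent uniform coordinates on the vertices, and let $J_\gamma$ be $J$ evaluated along the path to $\gamma$.

Adding i.i.d.\ shifts $\xi$ to such a Poisson process has the same effect in law as translating it by $-t_i\ln\E e^{-y_i\xi}$. Induction from the leaves therefore gives
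$c(J)=\E[\min_\gamma(E_\gamma+J_\gamma)-\min_\gamma E_\gamma]$.

A \emph{state} $\omega$ is a cascade $E$ together with a height $\ell\ge0$. Let $\nu$ be the law of $E$ times Lebesgue measure in $\ell$. Unmarked integrals, inner products and $L^2$ norms refer to $\nu$. Put $d_\gamma=\ell+\min E-E_\gamma$ and $S=\{\gamma:d_\gamma\ge0\}$. We say that $J$ \emph{kills} $\omega$ if $J_\gamma>d_\gamma$ for all $\gamma\in S$, and write $p_J(\omega)$ for the probability of this. Then
\begin{equation}\label{kill}
c(J)=\int p_J,\qquad p_{\min(J,J')}=p_Jp_{J'}\quad\text{for independent }J,J'.
\end{equation}

Let $N_i(\omega)$ be the number of ancestors of $S$ at depth $i$, and let $T_i=\{N_i=1\}$. Thus $T_0\supseteq T_1\supseteq\cdots$, and $T_0$ contains every state. On $T_i$ all leaves of $S$ share their coordinates up to level $i$, so we may condition on $\F_i$.

\begin{lem}\label{top}
For $i\ge1$ we have $\nu(T_i)=t_i$ and
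\begin{equation}\label{topeq}
\int_{T_i}\Pr[J\text{ kills }\omega\mid\F_i]=\frac{1-e^{-y_iV_i(J)}}{y_i}.
\end{equation}
For $i=0$ this holds with right side $V_0(J)$. If $J$ is bounded, $0\le i<D$ and $V=V_i(J)$, then
\begin{equation}\label{strip}
\frac12\,\E\Big(\frac{1-e^{-y_{i+1}V}}{y_{i+1}}\Big)^2\le\frac1{y_{i+1}-y_i}\int_{T_i\setminus T_{i+1}}p_J\le2\,\E\Big(\frac{1-e^{-y_iV/2}}{y_i}\Big)^2,
\end{equation}
where for $i=0$ the last ratio means $V/2$.
\end{lem}

\begin{proof}
Let $J^\eps$ equal $J$ if an independent coin of bias $\eps$, tossed at level $i$, succeeds, and $0$ otherwise. Then $p_{J^\eps}=\eps^{N_i}p_J$. The case $J\equiv\infty$, $\eps=1/2$ shows that $2^{-N_i}$ is integrable, so $c(J^\eps)/\eps\to\int_{T_i}p_J$ as $\eps\to0$. The recursion for $V$ gives $c(J^\eps)/\eps\to t_i\E(1-e^{-y_iV_i(J)})$. Taking $J\equiv\infty$ gives $\nu(T_i)$, and applying this to $J\1_A$ for $A\in\F_i$ gives \eqref{topeq}. For $i=0$ apply \eqref{kill} to $J\1_A$.

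Since $\E e^{-y_{i+1}V_{i+1}(J)}=\E e^{-y_{i+1}V}$, subtracting two instances of \eqref{topeq} gives
\[
\int_{T_i\setminus T_{i+1}}p_J=\E\int_{y_i}^{y_{i+1}}\frac{1-e^{-yV}(1+yV)}{y^2}\,dy .
\]
Now use $\frac12(1-e^{-x})^2\le1-e^{-x}(1+x)\le2(1-e^{-x/2})^2$ and the fact that $(1-e^{-x})/x$ decreases.
\end{proof}

For $Y$ of finite cost, the law \emph{tilted by $Y$} has conditional density $e^{-y_i(V_i(Y)-V_{i-1}(Y))}$ at each level $i\ge1$. Its density on $\F_i$ is
\begin{equation}\label{tilt}
q_i(Y)=\exp\Big(-y_iV_i(Y)+\sum_{l=1}^i(y_l-y_{l-1})V_{l-1}(Y)\Big),
\end{equation}
read as $0$ if $V_i(Y)=\infty$. A tilted law can again be generated level by level from uniform coordinates. If $V^Y_i$ denotes the recursion under this law, induction gives $V_i(Y+Z)=V_i(Y)+V_i^Y(Z)$.

\subsection{A spectral representation}

An \emph{ensemble} is a finite list of rates $\lambda_l$ and nonnegative variables $J^{(l)}$ of finite cost. Its \emph{profile} is $u=\sum_l\lambda_lp_{J^{(l)}}$. Let $X,X'$ be independent sums containing $\Po(\lambda_l)$ copies of each $J^{(l)}$, so that $c(X)=\int u$. Put
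\[
Y=\min(X,X'),\qquad F=c(Y),\qquad w=\int u-F\ge0 .
\]
The \emph{output} of the ensemble is $z=X'-X$ under the law tilted by $Y$. It is symmetric. For $\pi\in\{\pm1\}^S$ let $m_\pi(\omega)=\Pr[\pi_\gamma z_\gamma>d_\gamma\text{ for all }\gamma\in S]$, and let $\beta_u=2p_{z^+}\in[0,1]$.

Adding an independent $J$ to $X$ raises $Y$ by $\min(J,z^+)$, and $X'$ behaves symmetrically. By \eqref{kill},
\begin{equation}\label{grad}
\partial F/\partial\lambda_l=\langle\beta_u,p_{J^{(l)}}\rangle .
\end{equation}
Interpolating linearly between two ensembles shows that $F$ and $w$ depend only on $u$. It also shows that both are increasing in $u$ and $1$-Lipschitz in $L^1(\nu)$. So they extend to the convex cone $\C$ of $L^1$ limits of uniformly bounded sequences of profiles.

\emph{Dilution at level $i\ge1$} replaces each $(\lambda_l,J^{(l)})$ by $(\lambda_l/\eps,(J^{(l)})^\eps)$, as in the proof of Lemma \ref{top}. The profile becomes $\eps^{N_i-1}u$. Letting $\eps\to0$ shows that $u\1_{T_i}\in\C$. In the same way $\1_{T_i}\in\C$.

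\begin{lem}\label{spectral}
Let $u_1,\dots,u_d\in\C$. There are a measure $\sigma$ and a linear isometry $u\mapsto\hat u$ from their span in $L^2(\nu)$ into $L^2(\sigma)$ with the following property. For every nonnegative combination $u$ of the $u_l$ we have $\hat u\ge0$ and
\[
F(u)=\int f(\hat u)\,d\sigma,\qquad f(x)=x-\tfrac12(1-e^{-2x}).
\]
On these combinations, $w(u)-\frac12\int(1-e^{-2\hat u})\,d\sigma$ is linear and nonnegative.
\end{lem}

\begin{proof}
For two independent ensembles with profiles $u,\tilde u$,
\[
\min(X+\tilde X,X'+\tilde X')=Y+\tilde Y+\min(|z|,|\tilde z|)\1\{z\tilde z<0\}.
\]
Tilt by $Y+\tilde Y$, and use \eqref{kill} and the symmetry $\tilde m_{-\pi}=\tilde m_\pi$. This gives
\[
w(u)+w(\tilde u)-w(u+\tilde u)=\int\sum_\pi m_\pi\tilde m_\pi .
\]
The right side is a positive semidefinite kernel, and this property passes to $\C$. So $a\mapsto w(\sum a_lu_l)$ is a continuous, nonnegative, negative definite function on the semigroup $[0,\infty)^d$, vanishing at $0$. By the L\'evy--Khintchine formula \cite[Chapter 4]{BCR}, every such function has the form
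\[
a\cdot\theta+\frac12\int(1-e^{-2a\cdot x})\,\sigma(dx),
\]
with $\theta\in[0,\infty)^d$ and $\sigma$ a measure on $[0,\infty)^d\setminus\{0\}$. For $u=\sum a_lu_l$ put $\hat u(x)=a\cdot x$.

We claim that $F(\tau u)/\tau^2\to\|u\|^2$ as $\tau\to0$, for $u\in\C$. Given this, $w(\tau u)/\tau\to\int u$, so $\int u=a\cdot\theta+\int\hat u\,d\sigma$ for $a\ge0$. This is the formula for $F$. Since $f(\tau x)/\tau^2\uparrow x^2$, we also get $\int\hat u^2d\sigma=\|u\|^2$, and polarization extends this to the span.

For the claim, first let $u$ be a profile. Then $F(\tau u)=\int p_X^2$, where $X$ has rates $\tau\lambda_l$. The functions $p_X/\tau$ are uniformly bounded, converge pointwise to $u$, and have integral $\int u$. So they converge in $L^1$ and in $L^2$, which proves the claim for profiles. For profiles we now have
\[
\int(1-e^{-u})^2\le F(u)\le\|u\|^2,
\]
because $p_X\ge1-e^{-u}$ and $f(x)\le x^2$. These bounds pass to $\C$ and imply the claim there.
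\end{proof}

In particular $F$ is convex. So for a profile $u$ and any $v\in\C$,
\begin{equation}\label{tangent}
F(v)\ge F(u)+\langle\beta_u,v-u\rangle,\qquad w(u+v)-w(u)\le\langle1-\beta_u,v\rangle .
\end{equation}

One family of ensembles is explicit. Suppose that $J\in\{0,\infty\}$, and that $J=\infty$ is decided at level $i\ge1$ with an $\F_0$-measurable probability $\zeta$. With $\Pi,\Pi',\eta$ as in \eqref{SP}, the definitions give
\begin{equation}\label{hard}
F=-t_i\,\E\ln(\Pi+\Pi'-\Pi\Pi'),\qquad\beta_u=2\,\E\eta^{N_i}.
\end{equation}

We apply Lemma \ref{spectral} to a finite list containing $\1_{T_1},\dots,\1_{T_D}$ and every element of $\C$ whose transform we use. Let $Z_i$ be the set where the transform of $\1_{T_i}$ is positive. For an ensemble with a single entry $(\lambda,J)$, define its \emph{Hellinger exponent}
\[
H_i=\lambda\,\E\big(1-\sqrt{q_i(J)}\big)^2 .
\]

\begin{lem}\label{sectors}
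Let $i\ge1$. The following hold up to $\sigma$-null sets.
\begin{enumerate}
\item[(a)] $\sigma(Z_i)=2t_i\ln2$.
\item[(b)] For $v\in\C$, $\int_{Z_i^c}\hat v\,d\sigma\le\langle1-2^{1-N_i},v\rangle$. In particular, if $v$ vanishes off $T_i$ then $\hat v$ vanishes off $Z_i$, and $Z_{i+1}\subseteq Z_i$.
\item[(c)] If $u$ is the profile of $(\lambda,J)$, then $2\hat u\ge H_i$ on $Z_i$. For a limit in $\C$ of such profiles, the same holds with $\liminf H_i$.
\end{enumerate}
\end{lem}

\begin{proof}
In \eqref{hard} take $\zeta=\eps$ and rate $x/\eps$, and let $\eps\to0$. The profile tends to $x\1_{T_i}$, and $\Pi,\Pi'\to e^{-x}$. Hence $w(x\1_{T_i})=t_i\ln(2-e^{-x})$, and $x\to\infty$ gives (a). In this double limit $\beta_u\to2^{1-N_i}$, so \eqref{tangent} gives
\[
\frac12\int_{Z_i^c}(1-e^{-2\hat v})\,d\sigma\le\langle1-2^{1-N_i},v\rangle .
\]
Replacing $v$ by $\tau v$ and letting $\tau\to0$ gives (b).

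For (c), consider the ensemble $(j\lambda,J)$. Let $Q=e^{-y_i(V_i(X)-V_i(Y))}\le1$, and define $Q'$ from $X'$. Since $X=Y+z^-$ and $X'=Y+z^+$, Lemma \ref{top} under the tilted law gives
\[
\langle1-\beta_{ju},\1_{T_i}\rangle=t_i\,\E[q_i(Y)(Q+Q'-1)]\le t_i\,\E\big[q_i(Y)\sqrt{QQ'}\big].
\]
By \eqref{tilt} and $Y\le X$ we have $q_i(Y)Q\le q_i(X)$, and likewise for $X'$. Also $q_i(X)$ is a product of $\Po(j\lambda)$ independent copies of $q_i(J)$. So the right side is at most $t_i(\E\sqrt{q_i(X)})^2=t_ie^{-jH_i}$. With $v=\1_{T_i}$ we obtain
\[
\frac12\int e^{-2j\hat u}(1-e^{-2\hat v})\,d\sigma\le w(ju+v)-w(ju)\le t_ie^{-jH_i}.
\]
The second inequality passes to limits in $\C$. Now let $j\to\infty$.
\end{proof}

\subsection{The shape of an optimal trial}

Suppose that Lemma \ref{MainLem} fails for some $k$, $\alpha$ and $y_1,\dots,y_D$, which we now fix. Note that $0.693\le\kappa\le\ln2$ and $\Lambda\ge13.86$.

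A trial is determined by its iterated conditional laws. These form a symmetric element of the compact space obtained from $[-1,1]$ by passing $D+1$ times to the space of probability measures. Given the Poisson counts, each step of the recursion for $V$ is continuous on these spaces, and the result is bounded by the counts. So $\Gamma=\Gamma_{k,\alpha}$ is continuous. Choose a maximizer $h$, so that $\Gamma(h)>0$.

Put $b=2p_{h^+}\in[0,1]$ and $J=J_{k-1}$. The function $b$ vanishes at heights $\ell\ge1$. By \eqref{kill}, the profile of $(\lambda,J)$ is $u=\Lambda b^{k-1}$, and
\[
\Gamma(h)=F(u)-\int\Psi(u),\qquad\Psi(u)=(k-1)\kappa\,(u/\Lambda)^{k/(k-1)}=(k-1)\kappa b^k .
\]
We have $\Psi'(u)=b$. The function $\Psi''$ is decreasing, and is at least $\kappa/\Lambda^2$ on $(0,\Lambda]$. Set
\[
m=\int b^{k-1}>0,\qquad\eps_k=\frac{2^{2-k}}{\ln2},\qquad\theta=\frac1{30k},\qquad G=\{b\ge1-\theta\}.
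\]

\begin{lem}\label{apriori}
We have $\int b^{k-1}(1-b)\le\eps_km$, $\ \nu(G)\ge0.996\,m$, and $w(u)\le0.6933\,m$.
\end{lem}

\begin{proof}
Clip the output $z$ to $[-1,1]$. This is a trial $\tilde h$ with $\tilde b=\beta_u\1\{\ell<1\}$. By \eqref{tangent},
\[
0\ge\Gamma(\tilde h)-\Gamma(h)\ge\kappa\int\big(\tilde b^k-k\tilde bb^{k-1}+(k-1)b^k\big).
\]
The integrand is positive unless $\tilde b=b$. So $\beta_u=b$ almost everywhere on $\{\ell<1\}$.

Now use $h$ as a trial for $(k-1)$-SAT at density $2^{k-1}\kappa'$, where $\kappa'=\ln2-2^{2-k}$. By Theorem \ref{two}, Proposition \ref{MPprop} and continuity in the density, its value is at most $0$. Its profile is $(k-1)\kappa'b^{k-2}$, so \eqref{tangent} gives
\[
0\ge F(u)+\big\langle b,(k-1)\kappa'b^{k-2}-u\big\rangle-(k-2)\kappa'm=\Gamma(h)+\kappa'm-\kappa\int b^k .
\]
Thus $\int b^k\ge(1-\eps_k)m$, which is the first claim. Markov's inequality gives $\nu(G)\ge(1-\eps_k/\theta)m\ge0.996\,m$. Finally, $w(u)<\int(u-\Psi(u))\le\kappa(1+k\eps_k)m$.
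\end{proof}

Let $P_i=\Pr[h>0\mid\F_i]$, and define the \emph{overlap} $R_i=2\E P_i^2$, which increases with $i$. Looking at one leaf of $S$ shows that $b\le R_D$. Outside $T_{i+1}$, two leaves of $S$ have their last common ancestor at depth at most $i$. Hence
\begin{equation}\label{overlap}
b\le R_i\quad\text{outside }T_{i+1}.
\end{equation}
Define $R_*$ by $\Lambda R_*^{k-1}=0.07$, so that $0.757\le R_*<1-\theta$. Let $a$ be the first level with $R_a\ge R_*$, and let $g$ be the first level with $R_g\ge1-\theta$. These exist because $\nu(G)>0$. We have $a\le g$, and $G\subseteq T_g$ by \eqref{overlap}. For $i\ge1$ put
\[
A_i=\lambda\,\E\big(1-e^{-y_iV_i(J)/2}\big)^2 .
\]

\begin{lem}\label{level}
We have $y_gm\ge0.966$ and $A_g\ge5$.
\end{lem}

\begin{proof}
Call a copy of $J$ \emph{active} if $P_g>1/2$ for all $k-1$ of its inputs. By symmetry this has probability at most $2^{1-k}$. Enlarge the event within $\F_g$ so that its probability is exactly $2^{1-k}$. The numbers $M,M'$ of active terms in $X,X'$ are then independent $\Po(\Lambda)$ variables.

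We have $\E[P_g;P_g\le1/2]\le2\E P_g(1-P_g)\le\theta$. So for $\omega\in G$, the probability that $h^+$ kills $\omega$ and $P_g>1/2$ is at least $(1-3\theta)/2$. Write $y=y_g$ and $\zeta=1-e^{-yV_g(J)}$. By \eqref{topeq},
\begin{equation}\label{active}
\E[\zeta/y\mid\text{active}]\ge(1-3\theta)^{k-1}\nu(G)\ge0.89\,m,
\end{equation}
where $\zeta/y$ means $V_0(J)$ if $g=0$. If $g=0$, Jensen's inequality given $M,M'$ yields
\[
w(u)\ge\tfrac12\E|V_0(X)-V_0(X')|\ge0.89\,m\cdot\tfrac12\E|M-M'|>m,
\]
since $\frac12\E|M-M'|\ge\frac12\E|\Po(12)-12|>1.3$. This contradicts Lemma \ref{apriori}, so $g\ge1$.

Let $W=e^{-yV_g(X)}$ and $W'=e^{-yV_g(X')}$. We claim that
\begin{equation}\label{gini}
y\,w(u)\ge y\,w(u\1_{T_g})\ge\ln\frac{\E\max(W,W')}{\E W}=\ln(1+\Delta),\qquad\Delta=\frac{\E|W-W'|}{2\E W}.
\end{equation}
The first inequality is monotonicity. For the second, $y\int_{T_g}u=-\ln\E W$ by Lemma \ref{top}. Dilution at level $g$ preserves the law of $(W,W')$, and the diluted ensemble satisfies
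\[
yF\le-\E\ln\E[\max(W,W')\mid\F_{g-1}].
\]
One more term changes the conditional expectation by at most $\eps$, so its variance is at most $2\lambda\eps$ by the Poincar\'e inequality. Its negative logarithm is at most $-\ln(1-\eps)\,\Po(\lambda/\eps)$, which is uniformly integrable. Letting $\eps\to0$ proves \eqref{gini}.

Let $\bar\zeta=\E[\zeta\mid\text{active}]$. Then $\E[W\mid M]/\E W$ is the likelihood ratio of $\Po((1-\bar\zeta)\Lambda)$ to $\Po(\Lambda)$. By Jensen's inequality, $\Delta$ is at least the total variation distance between the two products of these laws taken in opposite orders. Put $x=0.89\,ym$, so $0<x\le\bar\zeta$ by \eqref{active}. We obtain
\[
\Delta\ge\int_{12(1-x)}^{12}\frac{e^{-v}v^{10}}{10!}\,dv\ge1.19\min(x,\tfrac13),\qquad
\Delta\ge1-e^{-\Lambda(1-\sqrt{1-x})^2}.
\]
For the first bound, thin one coordinate by the factor $12/\Lambda$ and test whether it is at most $10$. The second is the Hellinger bound.

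On the other hand, \eqref{gini} and Lemma \ref{apriori} give $\Delta\le e^{0.78x}-1$. The first bound therefore rules out $x\le1/3$, and then forces $x>0.42$. Three applications of the second give in turn
\[
\Delta>0.545,\quad x>0.55;\qquad\Delta>0.777,\quad x>0.73;\qquad\Delta>0.959,\quad x>0.86 .
\]
So $ym\ge0.966$. By convexity, $A_g\ge\Lambda(1-\sqrt{1-\bar\zeta})^2\ge5$.
\end{proof}

\begin{lem}\label{thin}
We have $y_a/y_g\ge\mu:=0.989$, and in particular $a\ge1$. For $a\le i<g$, the average $U_i$ of $u$ over $T_i\setminus T_{i+1}$ satisfies $0.028\le U_i\le2A_i/\mu$.
\end{lem}

\begin{proof}
Let $a\le i<g$, so that $G\subseteq T_{i+1}$. For $\omega\in G$ put $\phi_\omega=\Pr[h^+\text{ kills }\omega\mid\F_i]\le P_i$. Then $\E(P_i-\phi_\omega)\le\theta/2$, so $\E\phi_\omega\phi_{\omega'}\ge(R_i-2\theta)/2$ for $\omega,\omega'\in G$. Taking the conditional expectation of \eqref{topeq} at level $i+1$ gives
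\[
\frac{1-e^{-y_{i+1}V_i(J)}}{y_{i+1}}\ge\int_G\phi_\omega^{k-1}.
\]
Since $(R_i-2\theta)^{k-1}\ge0.91R_i^{k-1}$, the lower bound in \eqref{strip} yields
\begin{equation}\label{striplow}
\int_{T_i\setminus T_{i+1}}b^{k-1}\ge\tfrac12(y_{i+1}-y_i)\nu(G)^2(R_i-2\theta)^{k-1}\ge0.45\,(y_{i+1}-y_i)\,m^2R_i^{k-1}.
\end{equation}

On $[R_*,1-\theta]$ we have $R^{k-1}(1-R)\ge0.466/(k(k-1))$. The function is unimodal, so it suffices to check the ends. At $1-\theta$ it exceeds $0.032/k$. At $R_*$ we have $R_*^{k-1}\ge0.07/(k\ln2)$, and by concavity
\[
1-R_*\ge\frac{19}{k-1}\Big(1-(0.07/13.86)^{1/19}\Big)\ge\frac{4.615}{k-1}.
\]
Multiply \eqref{striplow} by $1-R_i$ and sum over $i$. By \eqref{overlap} and Lemma \ref{apriori},
\[
(y_g-y_a)\,m\le\frac{k(k-1)\eps_k}{0.45\cdot0.466}\le0.01 .
\]
With Lemma \ref{level} this gives $y_am\ge0.956$ and $y_a/y_g\ge0.989$.

Finally, $\nu(T_i\setminus T_{i+1})=(y_{i+1}-y_i)/(y_iy_{i+1})$. So \eqref{striplow} gives $U_i\ge0.45\cdot0.956^2\cdot0.07>0.028$, and the upper bound in \eqref{strip} gives $U_i\le2A_iy_{i+1}/y_i$.
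\end{proof}

Put $L=u\1_{T_a}\in\C$. Because the band of levels is thin, $A_i$ controls the Hellinger exponents.

\begin{lem}\label{gap}
For $a\le i\le g$, on $Z_i$ we have $2\hat u\ge0.967A_i-0.07$ and $2\hat L\ge0.967A_i$.
\end{lem}

\begin{proof}
Write $W_l=e^{-y_iV_l(J)}$, $Q=1-\sqrt{W_i}$ and $\E'=\E[\,\cdot\mid\F_{a-1}]$. By \eqref{tilt}, $q_i(J)=q_{a-1}(J)\,q$, where
\[
q=\prod_{l=a}^i(W_i/W_{l-1})^{\mu_l},\qquad\mu_a=\frac{y_a}{y_i},\qquad\mu_l=\frac{y_l-y_{l-1}}{y_i}\quad(l>a).
\]
Let $\rho=\E'\sqrt q$. Since $2\rho\sqrt{q_{a-1}}\le q_{a-1}+\rho^2$, we have $H_i\ge\lambda\E(1-\rho^2)$.

For $a\le l\le i$, the variable $W_{l-1}$ is the conditional $L^{y_l/y_i}$ norm of $W_l$, and $y_l/y_i\ge\mu$. So $W_{l-1}$ dominates the $L^\mu$ and $L^{1/2}$ norms of $W_i$ given $\F_{l-1}$. The $\mu_l$ sum to $1$, so the AM--GM inequality gives
\[
\rho\le\mu_a\rho'+1-\mu_a,\qquad\text{where }\rho'=\E'\sqrt{W_i/W_{a-1}}\le1 .
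\]
Therefore $1-\rho^2\ge\mu(1-\rho'^2)\ge\mu\big(W_{a-1}-(1-\E'Q)^2\big)$. Also
\[
W_{a-1}\ge\big(\E'(1-Q)^{2\mu}\big)^{1/\mu}\ge1-2\E'Q+(2\mu-1)\E'Q^2,
\]
by $(1-Q)^{2\mu}\ge1-2\mu Q+\mu(2\mu-1)Q^2$ and Bernoulli's inequality. Hence
\[
H_i\ge\mu(2\mu-1)A_i-\lambda\E(\E'Q)^2,\qquad \mu(2\mu-1)\ge0.967 .
\]
By \eqref{topeq}, $Q\le1-W_i\le\Pr[J>0\mid\F_i]$. So $\lambda\E(\E'Q)^2\le\Lambda R_{a-1}^{k-1}<0.07$. The same computation applies after dilution at level $a$, which leaves $A_i$ unchanged and makes the subtracted term at most $\lambda\eps$. Apply Lemma \ref{sectors}(c) in both cases.
\end{proof}

\subsection{Comparison with survey propagation}

\begin{lem}\label{SPbounds}
The SP fixed point satisfies $1-2^{1-k}\le2\E\eta\le1$, and $2\E\eta^j\le2^{1-j}+0.001$ for all $j\ge2$.
\end{lem}

\begin{proof}
The bounds hold at the start of the iteration and pass to weak limits, so we check that the SP map preserves them. By symmetry, the new law has
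\[
0\le1-2\E\eta=\E\frac{\Pi\Pi'}{\Pi+\Pi'-\Pi\Pi'}\le\E\Pi\le e^{-\Lambda(1-2^{1-k})^{k-1}}\le2^{1-k}.
\]
The variable $\xi=(\Pi-\Pi')/(\Pi+\Pi')$ is symmetric, and one more factor $1-\zeta$ changes it by at most $2\zeta$. The Poincar\'e inequality gives $\E\xi^2\le8\lambda\E\zeta^2\le8\Lambda\,(0.501)^{k-1}<0.001$. Since $\eta\le(1+\xi)/2$, the binomial theorem gives $2\E\eta^j\le2^{1-j}+\E\xi^2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{MainLem}]
Let $s$ be the first level with $s\ge a$ and $A_s\ge2.24$. By Lemma \ref{level}, $s\le g$. Replace $h^+$ by the variable that draws $\eta$ from the SP fixed point at level $0$, and at level $s$ becomes $\infty$ with probability $\eta$ and $0$ otherwise. The resulting profile is
\[
u_0=\Lambda b_0^{k-1},\qquad b_0=2\E\eta^{N_s}.
\]
By \eqref{hard}, $\beta_{u_0}=b_0=\Psi'(u_0)$. Moreover $\Gamma_0=F(u_0)-\int\Psi(u_0)$ is $t_s$ times the SP score, which is negative because $\alpha<\rsp$. We will reach a contradiction by showing that $\Gamma(h)\le\Gamma_0$.

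Put $\delta=u-u_0$. By \eqref{grad} and Lemma \ref{spectral}, the linear terms cancel and
\begin{equation}\label{taylor}
\Gamma(h)-\Gamma_0=\int\mathcal R\,d\sigma-\int B,
\end{equation}
where
\[
\mathcal R=f(\hat u)-f(\hat u_0)-f'(\hat u_0)\hat\delta=e^{-2\hat u_0}f(\hat\delta),\qquad
B=\Psi(u)-\Psi(u_0)-b_0\delta=\Psi(u)-b_0u+\kappa b_0^k .
\]

\emph{The site remainder on $Z_s$.} Here $2\hat u\ge2.09$ by Lemma \ref{gap}. For the SP ensemble, $q_s$ vanishes whenever the clause variable is infinite, so $H_s\ge\Lambda(2\E\eta)^{k-1}$. Thus $2\hat u_0\ge0.9999\Lambda$ by Lemmas \ref{sectors}(c) and \ref{SPbounds}. Taylor's formula gives
\begin{equation}\label{onZ}
\mathcal R=2\hat\delta^2\int_0^1\tau e^{-2\tau\hat u_0-2(1-\tau)\hat u}\,d\tau\le\frac{2e^{-2.09}\,\hat\delta^2}{(0.9999\Lambda-2.09)^2}\le C\hat\delta^2,
\qquad C=\frac{0.344}{\Lambda^2}\le0.0018 .
\end{equation}

\emph{The site remainder off $Z_s$.} Put $d=\delta\1_{T_a^c}-u_0\1_{T_a\setminus T_s}$. Then $\delta=L+d-u_0\1_{T_s}$, so $\hat\delta=\hat L+\hat d$ off $Z_s$ by Lemma \ref{sectors}(b). Write $x=1-e^{-2\hat L}\in[0,1]$. If $\hat\delta<0$, then $\mathcal R\le\hat\delta^2\le\hat d^2$. Otherwise
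\[
\mathcal R\le f(\hat L+|\hat d|)\le f(\hat L)+x|\hat d|+(1-x)\hat d^2\le f(\hat L)+\frac{x^2}{4(2+x)}+3\hat d^2 .
\]
In both cases
\[
\mathcal R\le\hat L-\tfrac12\chi(x)+3\hat d^2,\qquad\chi(x)=\frac{x(4+x)}{4+2x}.
\]
The function $\chi$ is nonnegative, increasing and concave on $[0,1]$. For $a\le i<s$, the set $Z_i\setminus Z_{i+1}$ has measure $2(t_i-t_{i+1})\ln2$. On it, $2\hat L\ge0.967A_i\ge0.478\,U_i$ by Lemmas \ref{thin} and \ref{gap}. Put $\iota(U)=\chi(1-e^{-0.478U})\ln2$. Combining these bounds with \eqref{onZ}, Lemma \ref{sectors}(b) and the isometry, we get
\begin{equation}\label{total}
\int\mathcal R\,d\sigma\le C\|\delta\|^2+3\|d\|^2+\int_{T_a\setminus T_s}(1-2^{1-N_s})u-\sum_{i=a}^{s-1}(t_i-t_{i+1})\,\iota(U_i).
\end{equation}
We compare this with $\int B$ on three sets of states.

\emph{On $T_s$.} Only the term $C\delta^2$ appears, and $B\ge\kappa\delta^2/(2\Lambda^2)\ge C\delta^2$.

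\emph{Outside $T_a$.} Here $u\le0.07$ by \eqref{overlap}. Also $N_s\ge2$, so $b_0\le0.501$ and $u_0\le0.07$. Since $\Psi''$ decreases, $B/\delta^2$ decreases in $u$ for fixed $u_0$. Evaluating at $u=0.07$,
\[
\frac B{\delta^2}\ge\frac{(1-1/k)R_*-0.501}{0.07}\ge3.1>3+C .
\]

\emph{On $T_i\setminus T_{i+1}$ for $a\le i<s$.} Again $b_0\le0.501$, so the case $u=0$ of the last inequality gives $\kappa b_0^k\ge(3+C)u_0^2$. We also have $\delta^2\le u^2+u_0^2$, $d=-u_0$ and $b_0\le2^{1-N_s}+0.001$. Hence
\[
C\delta^2+3d^2+(1-2^{1-N_s})u-B\le1.001u-\Psi(u)+Cu^2 .
\]
The right side is concave on $[0,\Lambda]$, so its average is at most its value at $U_i$. By Lemma \ref{thin} and the choice of $s$, we have $0.028\le U_i\le4.53$. Young's inequality gives $\Psi(U)\ge vU-\kappa v^k\ge vU-v^{20}\ln2$ for $v\in[0,1]$. So it suffices to find, for each $U\in[0.028,4.53]$, some $v$ with
\begin{equation}\label{final}
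(1.001-v)U+0.0018U^2+v^{20}\ln2\le\iota(U).
\end{equation}
The left side is convex in $U$ and the right side is concave, so on an interval it is enough to check the endpoints. Three intervals suffice:
\[
\begin{array}{c|c|c|c}
\text{interval}&v&\text{left side at the ends, at most}&\text{right side at the ends, at least}\\\hline
{[0.028,\,0.3]}&0.72&0.0089,\quad0.086&0.0091,\quad0.089\\
{[0.3,\,2]}&0.85&0.073,\quad0.337&0.089,\quad0.376\\
{[2,\,4.53]}&0.94&0.331,\quad0.515&0.376,\quad0.519
\end{array}
\]

Thus the right side of \eqref{total} is at most $\int B$. By \eqref{taylor}, $0<\Gamma(h)\le\Gamma_0<0$, a contradiction.
\end{proof}

\section{Discussion and Open Problems}

The value of $r_k$ remains open for $3\le k\le19$. Lemmas \ref{top}--\ref{sectors} do not involve $k$. The condition $k\ge20$ matters most in the width of the band in Lemma \ref{thin} and in inequality \eqref{final}. Sharper estimates should reach somewhat smaller $k$, but we expect $k=3$ to need new ideas.

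\begin{question}
Does $r_k$ equal the survey propagation prediction for $3\le k\le19$?
\end{question}

We have determined the threshold without describing the solutions near it. The comparison of \eqref{total} with $\int B$ has room to spare on each of the three sets of states, which may help with this.

\begin{question}
For $k\ge20$ and $\alpha$ just below $r_k$, is the exponential growth rate of the number of solution clusters the negative of the SP score?
\end{question}

Finally, Theorem \ref{replace} holds on every hypergraph. It therefore applies to any semi-random process of \cite{Per} whose rule ignores signs. Our proof of Theorem \ref{main}, in contrast, relies on Poisson degrees through Lemma \ref{spectral}.

\begin{question}
For which Achlioptas rules is the satisfiability threshold given by a one-step formula?
\end{question}

\end{document}
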